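\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CI}{\mathsf{CI}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}

\title{Sharp Counterfactual Inference from a Single Large Game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study inference on parameters and counterfactuals when the data are one realization of a game with $N$ players and the equilibrium selection rule is unrestricted. For parametric games with independent shocks, we construct confidence intervals that are valid in finite samples. They have minimax length, up to a change of order $\sqrt{\log N/N}$ in the share of players allowed to depart from best response. No condition is placed on the network or on the strength of interactions. We then determine when subnetwork inequalities reach this benchmark. On bounded-degree networks, they are asymptotically sharp for all finite-range games if and only if the networks are hyperfinite, in which case nearly optimal confidence sets come from linear programs. Otherwise they fail even for logit and probit games. For any $m=o(N)$, there are such games in which a parameter can be estimated consistently under every selection rule, while subnetworks of $m$ players exclude no point of a fixed interval.
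\end{abstract}

\maketitle

\section{Introduction}

Policy questions about entry, adoption and peer effects are usually posed in games that have many equilibria. A researcher who declines to say which equilibrium is played obtains bounds on the effect of a policy, and these bounds are often too wide to guide a decision. \citet{CS} respond by refining the identified set, keeping the parameter values whose predictions are least sensitive to the selection rule. They stress that a refinement is an added hypothesis, to be kept apart from what the data reveal. Before adopting one, then, a researcher would like to know how much of the width is forced by the data and how much is due to the method of inference.

With many independent plays of a small game, the sharp identified set answers this question \citep{GH,BMM}. In many applications, however, there is a single school, village or industry, and all of its members take part in one game. The selection rule may then depend on every shock at once, and sample averages need not converge. Methods designed for this setting either restrict selection and dependence, or use inequalities that are valid but not known to exhaust the model. The leading inequalities come from small subnetworks \citep{LZ,Sheng}. They give outer bounds \citep{Molinari}, and one might hope that the loss vanishes as the subnetworks grow.

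The goal of this paper is to determine what one large game reveals about a counterfactual, and when subnetworks suffice to learn it. The central object is a transport criterion $D(\theta,\theta')$. Roughly, it is the smallest share of players who must depart from best response for the parameter values $\theta$ and $\theta'$ to generate the same data. Let $\omega(\eta)$ be the largest disagreement between the counterfactual predictions of two values with $D\le\eta$. Consider the confidence intervals that are valid under every selection rule when a share $\eta\ge0$ of the players may deviate. We show that
\begin{align}\label{intro}
\omega(\eta-s_N)\ \le\ \text{minimax length}\ \le\ \omega(\eta+r_N),
\end{align}
where $s_N=O(N^{-1/2})$ and, in parametric models, $r_N=O(\sqrt{\log N/N})$. The bounds hold at each $N$ and on any network. A stronger version holds at each value of any list of summary statistics, so the interval also uses what those statistics reveal about selection.

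Our second result characterizes the networks on which subnetwork inequalities recover $D$. A sequence of networks is \emph{hyperfinite} if removing a small share of the links breaks it into pieces of bounded size \citep{Elek}. Lattices and bounded-degree planar networks are hyperfinite, and expanders are not. We show that subnetworks are asymptotically sharp for all finite-range games exactly when the networks are hyperfinite. Every other bounded-degree sequence carries a logit game, and a probit game, in which they fail. The failure can persist for subnetworks of any size $o(N)$, even when the whole network determines the parameter in the limit. In such a case the entire width of the bounds is due to the method.

Several papers are close to ours. \citet{GL} give finite-sample confidence sets from a single network with unrestricted selection. Their procedure is fast, and they do not claim sharpness. \citet{EKS} allow arbitrary dependence in selection across many small games. \citet{LH1} obtain finite-sample tests in incomplete models from optimal transport, and \citet{LH2} match auxiliary statistics in a sample of independent games. Limit theory for one large game has been developed under exchangeability \citep{Menzel} and under weak interactions with decentralized selection \citep{Leung}. To our knowledge, neither an optimality result such as (\ref{intro}) nor a characterization of when subnetworks are sharp has appeared before.

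The proofs borrow ideas from other fields. Combining pairwise tests over a net goes back to \citet{LeCam} and \citet{Birge}. Moduli such as $\omega$ were used by \citet{DL} and, for local misspecification, by \citet{AK}. Transport describes the limits of testing against an adversary who perturbs the data \citep{BT,BCM}, and our converse uses the blowing-up argument of \citet{AGK}. The positive result on hyperfinite networks parallels results on linear relaxations of constraint satisfaction problems \citep{RWZ}. The negative result draws on the parity constructions of \citet{Grigoriev} and \citet{Schoenebeck}. The new step there is to hide parities inside a monotone threshold game with full-support shocks, while matching both the shock and the outcome distributions exactly. The same geometric condition appears in the study of coordination by \citet{HRT}.

Section 2 describes the set-up and gives examples. Section 3 presents the sharp confidence sets and intervals. Section 4 studies subnetworks, and Section 5 concludes. The proofs are in the Appendix.

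\section{Counterfactual Analysis in a Single Large Game}

\subsection{Games with Unrestricted Selection}

There are $N$ players, each with finitely many actions, and $\cY$ is the set of action profiles. The researcher observes one profile $Y\in\cY$. Covariates and the network are observed and treated as fixed. Player $i$ has a shock $\eps_i$ in a standard Borel space, which the researcher does not observe. Its distribution is known; unknown features of it can be moved into the parameter $\theta\in\Theta$ by a quantile transformation.

Let $\ell_{i,\theta}(y,\eps_i)\in[0,1]$ be a measurable loss that is zero exactly when $y_i$ is a best response to $y_{-i}$. Define
\begin{align*}
c_\theta(y,\eps)=\frac1N\sum_{i=1}^N\ell_{i,\theta}(y,\eps_i).
\end{align*}
Thus $y$ is a pure-strategy Nash equilibrium if and only if $c_\theta(y,\eps)=0$. Our leading case is the \emph{zero-one loss}, for which $c_\theta$ is the share of players who do not best respond.

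\begin{assumption}\label{a1}
(i) $\eps_1,\dots,\eps_N$ are independent. (ii) For each $\theta\in\Theta$, an equilibrium exists almost surely.
\end{assumption}

For a tolerance $\eta\ge0$, let $\cP_\eta(\theta)$ be the set of distributions of $Y$ that arise from some joint distribution of $(Y,\eps)$ with $c_\theta(Y,\eps)\le\eta$ almost surely. The conditional distribution of $Y$ given $\eps$ is the selection rule. The usual model has $\eta=0$, and its sharp identified set at a distribution $P$ is $\Theta_P=\{\theta:P\in\cP_0(\theta)\}$. A tolerance near $N^{-1/2}$ represents a local misspecification of equilibrium behavior.

We measure the size of $\Theta$ by a bracketing number $M$.

\begin{assumption}\label{a2}
There are $M$ lists $(\ell_i^j)_{i\le N}$, $j=1,\dots,M$, of measurable $[0,1]$-valued functions of $(y,\eps_i)$, with averages $c^j$, and a map $\theta\mapsto j(\theta)$, such that $\ell_i^{j(\theta)}\le\ell_{i,\theta}$ for all $i$ and
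\begin{align*}
\E\max_{y\in\cY}\big(c_\theta(y,\eps)-c^{j(\theta)}(y,\eps)\big)\le N^{-1/2}.
\end{align*}
\end{assumption}

\subsection{Counterfactual Predictions}

Each $\theta$ gives a nonempty set $\Psi(\theta)\subset[0,1]$ of counterfactual predictions. For example, let $\tilde\Gamma_\theta(\eps)$ be the equilibrium set after a policy changes the covariates or the network, and let $h(y)\in[0,1]$ be the outcome of interest. If selection after the change is also unrestricted, the expected outcome ranges over
\begin{align*}
\Psi(\theta)=\Big[\E\min_{y\in\tilde\Gamma_\theta(\eps)}h(y),\ \E\max_{y\in\tilde\Gamma_\theta(\eps)}h(y)\Big].
\end{align*}
A singleton $\Psi(\theta)$ covers inference on a function of $\theta$. Fix $\alpha\in(0,1/2)$. An interval $\CI(Y)$ is \emph{$\eta$-valid} if $P\{\psi\in\CI(Y)\}\ge1-\alpha$ for all $\theta\in\Theta$, $\psi\in\Psi(\theta)$ and $P\in\cP_\eta(\theta)$.

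\subsection{Examples}\label{examples}

\subsubsection{Entry and Peer Effects}
Let
\begin{align}\label{binary}
Y_i=1\{z_i(Y_{-i})'\theta\ge\eps_i\},
\end{align}
where $z_i$ contains covariates and functions of the other actions, such as the number of active neighbors. This is the form of the entry game in \citet{CT}. Suppose that $\Theta$ is a bounded subset of a Euclidean space, $\|z_i\|\le L$, each $z_i$ takes at most $J$ values, and the shocks have densities bounded by $\bar f$.

Partition $\Theta$ into cells of diameter $b$, and let $\ell_i^j$ be the infimum of the zero-one loss over cell $j$. For $\theta$ in that cell, $\ell_i^j$ and $\ell_{i,\theta}$ agree at every $y$ unless $\eps_i$ is within $Lb$ of one of $J$ thresholds. Hence Assumption \ref{a2} holds with $b=(2JL\bar f\sqrt N)^{-1}$, and $\log M=O(\log N)$ if $J$ and $L$ grow polynomially. For arbitrary weights on the neighbors, one can take the loss to be the forgone payoff truncated at one. That loss is Lipschitz in $\theta$, so no bound on $J$ is needed.

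\subsubsection{Network Formation}
Pairwise stability with transfers also has the form (\ref{binary}). The players are the dyads, $Y_i$ indicates a link, and $z_i$ may include the number of common friends. The results of Section 3 apply without change.

\section{Sharp Inference from One Observation}

\subsection{Overview}

Choose any statistic $T:\cY\to[0,1]^q$, such as a list of choice frequencies or subnetwork frequencies. We allow $q=0$, in which case all terms involving $T$ are dropped. With $\|\cdot\|_\infty$ the maximum norm and $t\in[0,1]^q$, define
\begin{align}\label{D}
D_t(\theta,\theta')=\inf\ \E\min_{y\in\cY}\max\big\{c_\theta(y,\eps),\ c_{\theta'}(y,\eps'),\ \|T(y)-t\|_\infty\big\}.
\end{align}
The infimum is over couplings $(\eps,\eps')$ of two copies of the shock vector. The criterion measures how far the two parameter values are from producing a common outcome whose statistic equals $t$.

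When $q=0$ we write $D$. The infimum is attained (Lemma \ref{threshold}), so $D(\theta,\theta')=0$ if and only if $\cP_0(\theta)$ and $\cP_0(\theta')$ intersect. Equivalently, $\theta$ and $\theta'$ lie in a common sharp identified set.

The distribution of $Y$ cannot be estimated from one draw, and no function of $Y$ need concentrate. Our approach works with the shocks instead. Changing one shock moves the integrand in (\ref{D}) by at most $1/N$, even if it changes every action in every equilibrium. The solutions of the dual transport problem inherit this property, so they concentrate. They define a set $A$ of typical shock vectors, and we retain the parameter values that explain the data with a typical vector:
\begin{align}\label{C}
C_\eta(y)=\{\theta\in\Theta:\ c_\theta(y,e)\le\eta\text{ for some }e\in A\}.
\end{align}

\subsection{Characterization of What the Data Reveal}

For $\gamma\in(0,1)$, let
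\begin{align*}
r_N=\sqrt{\frac{2\log(2M^2N^{q/2}/\alpha)}{N}}+\frac4{\sqrt N},
\qquad s_N(\gamma)=\sqrt{\frac{2\log(1/\gamma)}{N}}.
\end{align*}

\begin{theorem}\label{main}
Suppose that Assumptions \ref{a1} and \ref{a2} hold. There is a set $A$ such that the following hold for every $\eta\ge0$.

(i) $P\{\theta\in C_\eta(Y)\}\ge1-\alpha$ for all $\theta\in\Theta$ and $P\in\cP_\eta(\theta)$.

(ii) For all $y\in\cY$ and $\theta,\theta'\in C_\eta(y)$, we have $D_{T(y)}(\theta,\theta')\le\eta+r_N$.

(iii) If $D_t(\theta,\theta')\le\eta-s_N(\gamma)$, there are random profiles $Y$ and $Y'$, with distributions in $\cP_\eta(\theta)$ and $\cP_\eta(\theta')$, such that
\begin{align*}
\Pr\{Y=Y'\text{ and }\|T(Y)-t\|_\infty\le\eta\}\ge1-\gamma.
\end{align*}
\end{theorem}

Parts (ii) and (iii) give the sense in which the set is sharp. Take any two values that it retains, and raise the tolerance by $r_N+s_N(\gamma)$. With probability $1-\gamma$, the two values can then generate identical data whose statistic is near the observed one. This concerns the whole profile $Y$, so it limits every procedure, including those that do not use $T$.

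The error $r_N$ vanishes whenever $\log M+q\log N=o(N)$. Thus $\Theta$ may be infinite dimensional, and the list of statistics may grow almost in proportion to $N$. Already for identical players who do not interact, the order $N^{-1/2}$ cannot be improved, since $D$ is then comparable to the difference in choice probabilities.

\subsection{Shortest Intervals for Counterfactuals}

Let $\CI_\eta(y)$ be the smallest closed interval that contains $\Psi(\theta)$ for all $\theta\in C_\eta(y)$. Write $|\CI|$ for the length of an interval, and define
\begin{align*}
\omega_t(\eta)=\sup\{|\psi-\psi'|:\ \psi\in\Psi(\theta),\ \psi'\in\Psi(\theta'),\ D_t(\theta,\theta')\le\eta\}.
\end{align*}
Here an empty set has length and supremum zero.

\begin{theorem}\label{length}
Suppose that Assumptions \ref{a1} and \ref{a2} hold, and let $\eta\ge0$.

(i) $\CI_\eta$ is $\eta$-valid, and $|\CI_\eta(y)|\le\omega_{T(y)}(\eta+r_N)$ for every $y$.

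(ii) Let $\CI$ be any $\eta$-valid interval. For all $t$, $\gamma$ and $0\le x<\omega_t(\eta-s_N(\gamma))$, there are $\theta\in\Theta$ and $P\in\cP_\eta(\theta)$ such that
\begin{align*}
P\{|\CI(Y)|>x\text{ and }\|T(Y)-t\|_\infty\le\eta\}\ge1-2\alpha-\gamma.
\end{align*}
\end{theorem}

Taking $q=0$ and $\gamma<1-2\alpha$ gives (\ref{intro}), where the minimax length is the infimum of $\max_y|\CI(y)|$ over $\eta$-valid intervals. No constant factor separates the two bounds.

The shift in tolerance is part of the result. We do not claim that $\CI_0$ is shortest among intervals that are valid only under exact equilibrium. The theorem shows that any interval with a smaller worst-case length loses its coverage once, in a parametric model with the zero-one loss, $O(\sqrt{N\log N})$ of the $N$ players may fail to optimize. This applies in particular to intervals obtained from a refinement.

By Theorem \ref{main}(ii), the larger set $\{\theta:D_{T(Y)}(\theta,\theta)\le\eta+r_N\}$ is also valid, and by (iii) each of its members can nearly reproduce the observed statistic. It needs no transport problem, because the coupling $\eps'=\eps$ is optimal when $\theta'=\theta$. One simulates shocks and solves the minimization in (\ref{D}). Even this is hard in the worst case,\footnote{Let a firm enter exactly when no neighbor does, and let $T$ be the share of entrants. Then $D_t(\theta,\theta)=0$ if the graph has a maximal independent set of size $tN$, while $D_t(\theta,\theta)\le x$ yields an independent set of size at least $(t-2x)N$. Approximating the independence number within a small enough constant share of $N$ is NP-hard on bounded-degree graphs \citep{PY,ALMSS}.} which leads us to local methods.

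\section{Inference from Subnetworks}

\subsection{Subnetwork Inequalities}

Let the players be the vertices of a graph $G$. A game has \emph{range} $\rho$ if $\ell_{i,\theta}$ depends on $y$ only through the players within distance $\rho$ of $i$. A statistic has range $\rho$ if each component is an average $T_l=N^{-1}\sum_iT_{l,i}$ of $[0,1]$-valued functions with the same property.

For a set $S$ of players, let $\Gamma_{S,\theta}(\eps_S)$ collect the restrictions to $S$ of the profiles that are equilibria for some value of the shocks outside $S$. The subnetwork inequalities are
\begin{align}\label{sub}
P\{Y_S\in E\}\le\Pr\{\Gamma_{S,\theta}(\eps_S)\cap E\ne\emptyset\}\quad\text{for all sets }E.
\end{align}
For $|S|\le m$, they use the distribution of only $m$ actions and $m$ shocks at a time. The criterion that uses all information of this kind is
\begin{align*}
D_t^{(m)}(\theta,\theta')=\inf\max\big\{\E c_\theta(Y,\eps),\ \E c_{\theta'}(Y',\eps'),\ \|\E T(Y)-t\|_\infty\big\}.
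\end{align*}
The infimum is over pairs $(Y,\eps)$ and $(Y',\eps')$ such that, whenever $|S|\le m$, both $\eps_S$ and $\eps'_S$ have the distribution specified by the model, and $Y_S$ and $Y'_S$ have a common distribution. The sets $S$ need not be connected.

A cheaper criterion uses one partition $\cB$ of the players into blocks of size at most $m$. Call a player \emph{interior} if everyone within distance $\rho$ is in her block, and let $\varphi$ be the share of players who are not interior. Let $c^\circ_\theta$ and $T^\circ_l$ be the sums that define $c_\theta$ and $T_l$, restricted to interior players and still divided by $N$. Denote by $X_1,\dots,X_{2q+2}$ the quantities
\begin{align}\label{X}
c_\theta^\circ(Y,\eps),\quad c_{\theta'}^\circ(Y,\eps'),\quad T_l^\circ(Y)-t_l,\quad t_l-\varphi-T_l^\circ(Y),\qquad l=1,\dots,q.
\end{align}
Define $D_t^{\cB}(\theta,\theta')=\inf\max_h\E X_h$. Here the infimum is over one distribution of $(Y_B,\eps_B,\eps'_B)$ for each block $B$, under which $\eps_B$ and $\eps'_B$ have the specified distribution.

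With zero-one losses, a shock matters only through finitely many best-response types. Then $D_t^{\cB}$ is the value of a linear program whose inputs are the probabilities of the types. It has $O(N)$ variables and constraints when $m$, $q$ and the number of actions per player are fixed.

\begin{theorem}\label{blocks}
Suppose that Assumption \ref{a1} holds and that the game and $T$ have range $\rho$. Let $b_N=\varphi+\sqrt{m\log(2q+2)/(2N)}$.

(i) $D_t^{\cB}\le D_t^{(m)}\le D_t\le D_t^{\cB}+b_N$.

(ii) Suppose also that Assumption \ref{a2} holds with $\{0,1\}$-valued brackets of range $\rho$. Then there is a confidence set that satisfies Theorem \ref{main}(i) and (ii) with $r_N+b_N$ in place of $r_N$. It is computed from at most $M^2N^{q/2}$ of these linear programs.
\end{theorem}

Suppose, for instance, that the blocks are identical separate markets and that $T$ lists the frequencies of market outcomes. Then $\varphi=0$. Averaging over markets shows that $D_t^{\cB}(\theta,\theta')=0$ if and only if both values lie in the one-market sharp identified set at $t$. Thus $D_t$ reproduces the classical answer up to $O(N^{-1/2})$.

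\subsection{When Subnetworks Are Sharp}

Let $(G_N)$ be a sequence of graphs with $N\to\infty$ vertices and degrees at most $\Delta$. It is \emph{hyperfinite} if, for every $\zeta>0$, there is $n$ such that each $G_N$ has a partition into blocks of size at most $n$ with at most $\zeta N$ edges between blocks.

We say that subnetworks are \emph{asymptotically sharp} for a class of games and statistics if, for each $\rho$ and $q$,
\begin{align*}
\lim_{m\to\infty}\limsup_{N\to\infty}\ \sup\big(D_t(\theta,\theta')-D_t^{(m)}(\theta,\theta')\big)=0.
\end{align*}
The supremum is over the members of the class with range $\rho$ on $G_N$, and over $t$, $\theta$ and $\theta'$.

Our counterexamples use a standard model of peer effects with the zero-one loss:
\begin{align}\label{peer}
Y_i=1\Big\{\beta x_i+\delta\sum_{j\ne i}w_{ij}\big(Y_j-\tfrac12\big)\ge\eps_i\Big\},\qquad x_i,w_{ij}\in\{0,1\}.
\end{align}
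Here $\delta>0$ is any fixed number, and the only unknown is $\beta\in[-1,1]$. The shocks have a common distribution function $F$ whose density is continuous, positive and symmetric about zero. This includes logit and probit.

\begin{theorem}\label{iff}
Fix $\delta$ and $F$. For a sequence $(G_N)$ of bounded degree, the following are equivalent.

(a) $(G_N)$ is hyperfinite.

(b) Subnetworks are asymptotically sharp for all games that satisfy Assumption \ref{a1} and all statistics.

(c) Subnetworks are asymptotically sharp for the games (\ref{peer}) with $q=0$.
\end{theorem}

The next result shows how large the loss can be.

\begin{theorem}\label{gap}
Fix $\delta$ and $F$. There is $\bar\beta>0$ with the following property. Let $1\le m_N=o(N)$. For every large $N$ there is a game (\ref{peer}), in which each player responds to at most five others, such that:

(i) Some $P\in\cP_0(0)$ satisfies (\ref{sub}) for every $|S|\le m_N$ at every $\beta\in[-\bar\beta,\bar\beta]$. Moreover, $D^{(m_N)}(0,\beta)=0$ for these $\beta$.

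(ii) The confidence set $C_0(y)$ of Theorem \ref{main}, with $q=0$, has diameter $O((m_N/N)^{1/6})$ uniformly in $y$.
\end{theorem}

The same contrast holds for any counterfactual that is a smooth, strictly monotone function of $\beta$. An example is the adoption rate $F(\beta)$ of a player with $x_i=1$ when peer effects are removed.

The games in these theorems have a few small groups with multiple equilibria, and many followers who each respond to several groups. A small set of followers depends on more groups than it has members. Selection within those groups can be correlated with the followers' shocks, and this imitates a change in $\beta$. In the whole network the groups are far outnumbered, so selection has too few degrees of freedom to sustain the imitation. No small subnetwork registers this constraint.

\section{Conclusion}

One realization of a game with independent shocks supports counterfactual intervals that are valid under every selection rule and optimal up to a local perturbation of equilibrium behavior. The modulus $\omega$ gives the width that a researcher must either accept or remove by a further hypothesis. On hyperfinite networks, subnetworks recover the underlying criterion. On any other bounded-degree networks they can miss it, even in logit and probit games.

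Two questions remain open. Our counterexamples use directed links and two kinds of players, and we do not know the size of the loss in a homogeneous game on a random regular graph. It would also be useful to find tractable whole-network inequalities that recover most of what subnetworks miss.

\section{Appendix: Mathematical Proofs}

A function has \emph{bounded differences} if changing the coordinate of one player changes its value by at most $1/N$. We use four standard facts. In the first two, $V$ and $V'$ are random elements of compact metric spaces.

\begin{itemize}
\item[(K)] For a continuous cost $k$, the minimum of $\E k(V,V')$ over couplings is attained. It equals $\E a(V)+\E b(V')$ for some continuous $a,b$ with $a(v)=\min_{v'}\{k(v,v')-b(v')\}$ and $b(v')=\min_v\{k(v,v')-a(v)\}$ \citep[Theorem 5.10]{Villani}.
\item[(S)] For an open set $O$, the minimum of $\Pr\{(V,V')\in O\}$ over couplings is attained. It equals the supremum of $\Pr\{V\in A\}+\Pr\{V'\in A'\}-1$ over compact $A,A'$ with $A\times A'\subset O$ \citep{Strassen}.
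\item[(M)] If $a$ is a function of $N$ independent variables with bounded differences, then $\Pr\{a\le\E a-s\}\le\exp(-2Ns^2)$ for $s\ge0$ \citep{McD}.
\item[(H)] Suppose that each of $p$ random variables is a centered sum of independent terms whose squared ranges add to at most $v$. Then their maximum has expectation at most $\sqrt{v\log p/2}$. This is the usual consequence of Hoeffding's lemma.
\end{itemize}

\subsection{Proofs of Theorems \ref{main} and \ref{length}}

\begin{lemma}\label{threshold}
Let $c,c'$ be the averages of two lists of $[0,1]$-valued losses, and let
\begin{align*}
k(e,e')=\min_y\max\{c(y,e),\ c'(y,e'),\ \|T(y)-t\|_\infty\}.
\end{align*}
The infimum $D$ of $\E k(\eps,\eps')$ over couplings is attained. For $s>0$ and $\gamma=\exp(-2Ns^2)$:

(i) There are measurable sets $A,A'$ of shock vectors, each of probability at least $1-\gamma$, such that $k\ge D-2s$ on $A\times A'$.

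(ii) There is a coupling with $\Pr\{k(\eps,\eps')>D+2s\}\le\gamma$.
\end{lemma}

\noindent\textbf{Proof:} Let $V_i=\ell_i(\cdot,\eps_i)\in[0,1]^{\cY}$ and $V=(V_1,\dots,V_N)$, and define $V'$ from the second list. Each of $V$ and $V'$ has independent coordinates and lies in a compact space. The cost $k$ is a continuous function of $(V,V')$ with bounded differences in each argument. Every coupling of $V$ and $V'$ lifts to a coupling of the shocks, by drawing $\eps$ given $V$ and $\eps'$ given $V'$. We may therefore work with $V$ and $V'$, and attainment follows from (K).

(i) Take $a,b$ from (K). They are minima of functions with bounded differences, so they have bounded differences. By (M), the sets $A=\{a\ge\E a-s\}$ and $A'=\{b\ge\E b-s\}$ have probability at least $1-\gamma$. On their product, $k\ge a+b\ge D-2s$.

(ii) Suppose not. By (S), there are compact sets $A,A'$, each of probability greater than $\gamma$, with $k>D+2s$ on $A\times A'$. Let $h(v)$ be the smallest share of the coordinates of $v$ that must be changed to reach $A$, and define $h'$ from $A'$. These functions are lower semicontinuous and have bounded differences. By (M),
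\begin{align*}
\gamma<\Pr\{h(V)=0\}\le\exp\{-2N(\E h)^2\}.
\end{align*}
Hence $\E h<s$, and likewise $\E h'<s$. Bounded differences of $k$ give $k(v,v')\ge D+2s-h(v)-h'(v')$ everywhere. Taking expectations under an optimal coupling gives $D>D$, a contradiction. $\blacksquare$
\medskip

\noindent\textbf{Proof of Theorem \ref{main}:} Take a grid of $\lceil\sqrt N/2\rceil^q\le N^{q/2}$ points such that every point of $[0,1]^q$ is within $N^{-1/2}$ of one of them. Put
\begin{align}\label{s}
s=\sqrt{\log(2M^2N^{q/2}/\alpha)/(2N)},
\end{align}
so that $r_N=2s+4N^{-1/2}$. For each ordered pair $(j,j')$ and each grid point $t$, apply Lemma \ref{threshold}(i) to $c^j$ and $c^{j'}$. Denote the cost by $k_{jj't}$ and the value by $D_t(j,j')$. Let $A$ be the intersection of all the resulting sets. There are at most $2M^2N^{q/2}$ of them, so $\Pr\{\eps\in A\}\ge1-\alpha$.

(i) If $c_\theta(Y,\eps)\le\eta$ and $\eps\in A$, then $\theta\in C_\eta(Y)$ by (\ref{C}).

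(ii) Let $e,e'\in A$ satisfy $c_\theta(y,e)\le\eta$ and $c_{\theta'}(y,e')\le\eta$. Let $j=j(\theta)$ and $j'=j(\theta')$, and let $t$ be a grid point nearest to $T(y)$. Since the brackets lie below the losses,
\begin{align*}
D_t(j,j')-2s\le k_{jj't}(e,e')\le\eta+N^{-1/2}.
\end{align*}
Replacing $c^j$ by $c_\theta$, $c^{j'}$ by $c_{\theta'}$, and $t$ by $T(y)$ raises the expected cost of any coupling by at most $N^{-1/2}$ each. Hence
\begin{align}\label{transfer}
D_{T(y)}(\theta,\theta')\le D_t(j,j')+3N^{-1/2},
\end{align}
which is at most $\eta+r_N$.

(iii) Apply Lemma \ref{threshold}(ii) to $c_\theta$ and $c_{\theta'}$, now with $2s=s_N(\gamma)$. This gives a coupling under which $k\le\eta$ with probability at least $1-\gamma$. On that event, let $Y=Y'$ be the first minimizer in the definition of $k$, in a fixed ordering of $\cY$. Otherwise let $Y$ and $Y'$ be the first equilibria at $(\theta,\eps)$ and $(\theta',\eps')$. $\blacksquare$
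\medskip

\noindent\textbf{Proof of Theorem \ref{length}:} Part (i) follows from Theorem \ref{main}(i) and (ii). For (ii), choose $\psi\in\Psi(\theta)$ and $\psi'\in\Psi(\theta')$ with $|\psi-\psi'|>x$ and $D_t(\theta,\theta')\le\eta-s_N(\gamma)$. Take $Y,Y'$ from Theorem \ref{main}(iii). With probability at least $1-2\alpha-\gamma$, we have $Y=Y'$, $\|T(Y)-t\|_\infty\le\eta$, $\psi\in\CI(Y)$ and $\psi'\in\CI(Y')$. On this event, $|\CI(Y)|>x$. $\blacksquare$

\subsection{Proof of Theorem \ref{blocks}}

Let $\bar X_1,\dots,\bar X_{2q+2}$ denote $c_\theta$, $c_{\theta'}$, $T_l-t_l$ and $t_l-T_l$, in the order of (\ref{X}). Then $X_h\le\bar X_h\le X_h+\varphi$.

(i) Take a pair that is feasible for $D_t^{(m)}$. For each block $B$, the variables $Y_B$ and $Y'_B$ have the same distribution, so $(Y_B,\eps_B)$ and $(Y'_B,\eps'_B)$ can be joined with $Y_B=Y'_B$. As $X_h\le\bar X_h$, this gives $D_t^{\cB}\le D_t^{(m)}$. Taking an optimal coupling in (\ref{D}), with $Y=Y'$ a minimizer, gives $D_t^{(m)}\le D_t$.

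For the last inequality, take any feasible block distributions and draw the blocks independently. Both $\eps$ and $\eps'$ then have the full product distribution, so
\begin{align*}
D_t\le\E\max_h\bar X_h\le\max_h\E X_h+\varphi+\E\max_h(X_h-\E X_h).
\end{align*}
Each $X_h$ is a constant plus independent block terms with ranges at most $|B|/N$, and $\sum_B|B|^2/N^2\le m/N$. Now apply (H). The argument holds for any two lists of losses of range $\rho$, including brackets.

(ii) Use the grid and the number $s$ in (\ref{s}). Fix $(j,j',t)$ and form (\ref{X}) from the two brackets. By the minimax theorem, there are weights $\lambda_h\ge0$, adding to one, such that $D_t^{\cB}(j,j')$ is the minimum of $\sum_h\lambda_h\E X_h$ over block distributions. This minimization separates into one finite transport problem per block, whose cost is a minimum over $y_B$. Apply (K) in each block and add the results. We obtain functions $a(e)$ and $b(e')$ that are additive over blocks, have bounded differences, and satisfy
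\begin{align}\label{dual}
\E a+\E b=D_t^{\cB}(j,j'),\qquad a(e)+b(e')\le\sum_h\lambda_hX_h(y,e,e')\ \text{ for all }y,e,e'.
\end{align}
Define
\begin{align*}
f(y)=\max_e\{a(e)-\lambda_1X_1(y,e)\},\qquad f'(y)=\max_{e'}\{b(e')-\lambda_2X_2(y,e')\}.
\end{align*}
Both are computed block by block. The triple $(j,j',t)$ rejects $j$ if $f(y)<\E a-s-\lambda_1\eta$, and rejects $j'$ if $f'(y)<\E b-s-\lambda_2\eta$. Retain $\theta$ if no triple rejects $j(\theta)$.

By (M), with probability at least $1-\alpha$ we have $a(\eps)\ge\E a-s$ and $b(\eps)\ge\E b-s$ for all triples. On that event, $c_\theta(Y,\eps)\le\eta$ implies that $\theta$ is retained. This proves coverage.

Suppose that $\theta$ and $\theta'$ are both retained at $y$. Consider the triple with $j=j(\theta)$, $j'=j(\theta')$ and $t$ nearest to $T(y)$. By (\ref{dual}),
\begin{align*}
D_t^{\cB}(j,j')-2s-\eta\le f(y)+f'(y)\le\sum_{h\ge3}\lambda_hX_h(y)\le N^{-1/2}.
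\end{align*}
Part (i) and (\ref{transfer}) give $D_{T(y)}(\theta,\theta')\le\eta+r_N+b_N$. $\blacksquare$

\subsection{Auxiliary Results on Games with Groups and Followers}

Let $d\in\{3,5\}$. Consider a game (\ref{peer}) with the following structure.
\begin{itemize}
\item There are $n_Z$ disjoint \emph{groups} of three players. Each member responds to the other two. One member of each group is its \emph{leader}.
\item There are $n_F$ \emph{followers}. Follower $i$ responds to the leaders of a set $Z_i$ of $d$ groups.
\item All other players are isolated. We set $x_i=1$ for followers and $x_i=0$ otherwise.
\end{itemize}
Write $a_s=\delta(s-d/2)$, and let $S_i$ be the number of active leaders in $Z_i$. Follower $i$ is active when $\eps_i\le\beta+a_{S_i}$. Let $\kappa>0$ and $\bar\kappa$ be the minimum and maximum of the density of $F$ on $[a_{-1}-1,\ a_{d+1}+1]$.

Call the game \emph{$m$-expanding} if every nonempty set $I$ of at most $m$ followers satisfies
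\begin{align}\label{expand}
\Big|\bigcup_{i\in I}Z_i\Big|>\frac{3d-1}4\,|I|.
\end{align}

\begin{lemma}\label{separate}
For $\beta,\beta'\in[-1,1]$,
\begin{align*}
D(\beta,\beta')\ge\frac{n_F}{2N}\Big(\kappa|\beta-\beta'|-\sqrt{2n_Z/n_F}\Big).
\end{align*}
\end{lemma}

\noindent\textbf{Proof:} Let $\beta'\ge\beta$. Let $\nu_\beta(y,\eps)$ be the number of followers whose best response to $y$ is to be active. It differs from the number of active followers in $y$ by at most $Nc_\beta(y,\eps)$. Hence
\begin{align*}
2N\max\{c_\beta(y,\eps),c_{\beta'}(y,\eps')\}\ge\nu_{\beta'}(y,\eps')-\nu_\beta(y,\eps).
\end{align*}
For each fixed $y$, the right side has mean at least $\kappa(\beta'-\beta)n_F$. The counts depend on $y$ only through the $2^{n_Z}$ profiles of the leaders. By (H), each of $\max_y(\E\nu_{\beta'}-\nu_{\beta'})$ and $\max_y(\nu_\beta-\E\nu_\beta)$ has expectation at most $\sqrt{n_Fn_Z/2}$. Minimize over $y$ and take expectations under any coupling. $\blacksquare$

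\begin{lemma}\label{hide}
There is $\bar\beta\in(0,1]$, depending only on $(\delta,F,d)$, with the following property. In an $m$-expanding game, let $Y$ be the equilibrium at $\beta=0$ obtained when each group independently selects uniformly among its equilibria. For each $|\beta|\le\bar\beta$ there is a pair $(Y',\eps')$ such that $c_\beta(Y',\eps')=0$ almost surely and, whenever $|S|\le m$, the vector $\eps'_S$ is i.i.d.\ with distribution $F$ and $Y'_S$ is distributed as $Y_S$.
\end{lemma}

It follows that $D^{(m)}(0,\beta)=0$, and that the distribution of $Y$ satisfies (\ref{sub}) at $\beta$ for all $|S|\le m$.
\medskip

\noindent\textbf{Proof:} \emph{Step 1: one group.} Let $u$ be the three shocks of a group and $\xi\in\{0,1\}^3$ its selected equilibrium. An equilibrium exists because best responses are monotone. A member's thresholds are $-\delta$, $0$ and $\delta$ when zero, one and two of the others are active. Her \emph{type} is the least number of active others at which she is active, and is $3$ if she is never active. Every profile of types has positive probability. We have the following pairs of equilibria:
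\begin{center}
\begin{tabular}{c|c}
types & two of the equilibria\\ \hline
$(0,2,2)$ & $(1,0,0)$ and $(1,1,1)$\\
$(1,1,3)$ & $(1,1,0)$ and $(0,0,0)$\\
$(1,1,1)$ & $(0,0,0)$ and $(1,1,1)$
\end{tabular}
\end{center}
Let $\mathcal K$ be the Markov kernel on $\{0,1\}^3$ that draws $u$ given $\xi$ and then draws a new $\xi$ given $u$. The distribution of $\xi$ is stationary for $\mathcal K$. The table and its permutations show that $\mathcal K$ is irreducible.

Let $\sigma(\xi)=1$ if the leader is active and $\sigma(\xi)=-1$ otherwise. By the symmetry of $F$, the map $(u,\xi)\mapsto(-u,\mathbf 1-\xi)$ preserves the joint distribution, so $\E\sigma=0$. By irreducibility, the equation $h-\mathcal Kh=\sigma$ has a solution $h$. Put
\begin{align*}
v=h(\xi)-\E[h(\xi)\mid u],\qquad \tilde v=\sigma-v.
\end{align*}
These variables are bounded. Since $\E[v\mid\xi]=(h-\mathcal Kh)(\xi)=\sigma$, they satisfy
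\begin{align}\label{split}
\sigma=v+\tilde v,\qquad\E[v\mid u]=0,\qquad\E[\tilde v\mid\xi]=0.
\end{align}

\emph{Step 2: splitting a parity.} Index the groups by $z$, and write $\mathbf u=(u_z)$ and $\boldsymbol\xi=(\xi_z)$. For a follower $i$,
\begin{align*}
(-1)^{d-S_i}=\prod_{z\in Z_i}(v_z+\tilde v_z)=H_i+\tilde H_i.
\end{align*}
Here $H_i$ collects the monomials of the expansion in which a majority of the factors are $v$'s. Since $d$ is odd, a majority of the factors in each monomial of $\tilde H_i$ are $\tilde v$'s. We have $|H_i|\le\bar H$ for a constant $\bar H\ge1$ that depends only on $(\delta,F,d)$. We claim that, for every nonempty set $I$ of at most $m$ followers,
\begin{align}\label{zero}
\E\Big[\prod_{i\in I}H_i\,\Big|\,\mathbf u\Big]=0,\qquad\E\Big[\prod_{i\in I}\tilde H_i\,\Big|\,\boldsymbol\xi\Big]=0.
\end{align}

Call a group \emph{private} if it belongs to $Z_i$ for exactly one $i\in I$. There are at least $2|\bigcup_{i\in I}Z_i|-d|I|$ private groups, and this exceeds $(d-1)|I|/2$ by (\ref{expand}). So for some $i\in I$, a majority of the groups in $Z_i$ are private. Two majorities of $Z_i$ intersect. Hence each monomial of $H_i$ contains a factor $v_z$ with $z$ private. Group $z$ enters no other factor of that monomial and no other $H_{i'}$, $i'\in I$. The groups are independent given $\mathbf u$, so the first equality follows from (\ref{split}). The groups are also independent given $\boldsymbol\xi$, and the same argument with $\tilde v_z$ gives the second.

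\emph{Step 3: the shocks.} Let $g$ be the continuous piecewise linear function with knots $\beta+a_s$, $s=-1,\dots,d+1$, that vanishes at and beyond the two end knots and has
\begin{align*}
g(\beta+a_s)=(-1)^{d-s}\big(F(a_s)-F(\beta+a_s)\big),\qquad s=0,\dots,d.
\end{align*}
Its slopes are at most $2\bar\kappa|\beta|/\delta$ in absolute value. Set $\bar\beta=\min\{1,\ \kappa\delta/(2\bar\kappa\bar H)\}$. For $|\beta|\le\bar\beta$, the function $F+H_ig$ is a continuous distribution function.

In $(Y',\eps')$, the groups and the isolated players have the same shocks and actions as in the construction of $Y$. Given these, draw the followers' shocks $\eps'_i$ independently from $F+H_ig$, and set $Y'_i=1\{\eps'_i\le\beta+a_{S_i}\}$. Then $Y'$ is an equilibrium at $(\beta,\eps')$.

For a set $I$ of at most $m$ followers and real numbers $b_i$, expanding the product and using (\ref{zero}) gives
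\begin{align*}
\Pr\{\eps'_i\le b_i,\ i\in I\mid\mathbf u\}=\E\Big[\prod_{i\in I}\big(F(b_i)+H_ig(b_i)\big)\,\Big|\,\mathbf u\Big]=\prod_{i\in I}F(b_i).
\end{align*}
The isolated players are independent of everything else. This proves the claim about $\eps'_S$.

\emph{Step 4: the outcomes.} By Step 2 and the definition of $g$,
\begin{align*}
\Pr\{Y'_i=1\mid\mathbf u,\boldsymbol\xi\}=F(\beta+a_{S_i})+H_i\,g(\beta+a_{S_i})=F(a_{S_i})-\tilde H_i\,g(\beta+a_{S_i}).
\end{align*}
Each $S_i$ is a function of $\boldsymbol\xi$. Expanding the product and using (\ref{zero}) again,
\begin{align*}
\Pr\{Y'_i=1,\ i\in I\mid\boldsymbol\xi\}=\prod_{i\in I}F(a_{S_i})=\Pr\{Y_i=1,\ i\in I\mid\boldsymbol\xi\}
\end{align*}
whenever $|I|\le m$. These probabilities determine the joint distribution of $\boldsymbol\xi$ and the actions of any $m$ followers. $\blacksquare$

\subsection{Proof of Theorem \ref{iff}}

Suppose that (a) holds. A partition with at most $\zeta N$ edges between blocks has $\varphi\le2\zeta(\Delta+1)^\rho$. Since $\zeta$ is arbitrary, Theorem \ref{blocks}(i) gives (b). Clearly (b) implies (c).

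Now suppose that (a) fails. Then there is $\zeta\in(0,1)$ such that, for every $n$, some $G_N$ has no partition into blocks of size at most $n$ with at most $\zeta N$ edges between blocks. Any such $N$ exceeds $n$. Take $d=3$, with $\kappa$ and $\bar\beta$ as above. Fix an integer $K\ge\max\{8,\ 16/(\kappa\bar\beta)^2\}$, and set
\begin{align*}
J=(\Delta+1)^{2K},\qquad\lambda^2=1-\frac{\zeta^2}{16\Delta^2}.
\end{align*}
Fix an integer $\tau$ with $12J\lambda^{2\tau}\le1$, and let $\rho=\tau+2K$. None of these constants depends on $m$. Given $m$, take any $n\ge(\Delta+1)^{m(2\tau+4K)}$ and a corresponding graph $G_N$. We construct on it an $m$-expanding game of range $\rho$.

\emph{Step 1: an expanding part of the graph.} Let $e(S,S')$ be the number of edges between $S$ and $S'$. Start with $U$ equal to the vertex set. As long as there is a nonempty $S\subset U$ with $|S|\le n$ and $e(S,U\setminus S)\le\zeta|S|/2$, make $S$ a block and remove it from $U$. Splitting the final $U$ into singletons would give a partition with at most $\zeta N/2+\Delta|U|/2$ edges between blocks. Therefore $|U|>\zeta N/\Delta$, and
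\begin{align}\label{iso}
e(S,U\setminus S)>\zeta|S|/2\quad\text{for all nonempty }S\subset U\text{ with }|S|\le n.
\end{align}
From now on we work in the graph induced on $U$. By (\ref{iso}), each of its components has more than $n$ vertices.

\emph{Step 2: a random walk.} Let $\mathcal L$ be the Laplacian of this graph and let $R=\mathrm{Id}-\mathcal L/(2\Delta)$. The matrix $R$ is symmetric and stochastic, with eigenvalues in $[0,1]$. Let $f$ be a function on $U$ supported on at most $n$ vertices, and let $\|\cdot\|$ be the Euclidean norm. Applying (\ref{iso}) to the level sets of $f^2$, and then the Cauchy--Schwarz inequality, gives
\begin{align*}
\frac\zeta2\|f\|^2\le\sum_{\text{edges }ij}|f_i^2-f_j^2|\le\langle f,\mathcal Lf\rangle^{1/2}(2\Delta)^{1/2}\|f\|.
\end{align*}
Consequently,
\begin{align}\label{contract}
\|Rf\|^2\le\langle f,Rf\rangle\le\lambda^2\|f\|^2.
\end{align}

\emph{Step 3: the groups.} Let $Z\subset U$ be a maximal set with pairwise distances greater than $2K$. The balls of radius $K$ around its points are disjoint, and each has more than $K$ vertices. Hence $|Z|\le|U|/K$. Form a group from each $z\in Z$, as leader, and two other vertices of its ball.

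Map each $i\in U$ to a nearest point $\pi(i)\in Z$. By maximality, $\pi(i)$ is within distance $2K$ of $i$, so each fiber of $\pi$ has at most $J$ points. The matrix $\Pi(i,z)=1\{\pi(i)=z\}$ therefore has squared operator norm at most $J$.

Let $Q=R^\tau\Pi$, whose rows are probability distributions on $Z$. Apply $Q^\top Q=\Pi^\top R^{2\tau}\Pi$ up to $m$ times to the indicator of a point $z$. Every function on $U$ that arises along the way is supported within distance $m(2\tau+4K)$ of $z$, and so on at most $n$ vertices. Thus (\ref{contract}) applies at each multiplication by $R$, and
\begin{align}\label{trace}
\operatorname{tr}(Q^\top Q)^p\le|Z|\,(J\lambda^{2\tau})^p,\qquad p=1,\dots,m.
\end{align}

\emph{Step 4: the followers.} Each vertex $i\in U$ outside the groups is a candidate, and independently makes three independent draws from $Q(i,\cdot)$. The draws define a bipartite multigraph between candidates and groups. A cycle through $p$ distinct candidates uses an ordered pair of distinct draws of each of them. The case $p=1$ is a candidate who draws the same group twice. By (\ref{trace}), the expected number of cycles with $p\le m$ is at most
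\begin{align*}
\sum_{p=1}^m6^p\operatorname{tr}(Q^\top Q)^p\le|Z|\sum_{p\ge1}2^{-p}=|Z|.
\end{align*}
Fix draws with at most $|Z|$ such cycles, and discard one candidate from each cycle. The remaining candidates are the followers, and $Z_i$ is the set drawn by $i$. All other players outside the groups are isolated. The resulting game has range $\rho$.

Each $Z_i$ has three elements. Any nonempty set $I$ of at most $m$ followers forms, with its groups, a forest with $3|I|$ edges. Hence $|\bigcup_{i\in I}Z_i|\ge2|I|+1$, which gives (\ref{expand}) for $d=3$.

\emph{Step 5: the gap.} We have $n_F\ge|U|-4|Z|\ge|U|/2>\zeta N/(2\Delta)$ and $n_Z/n_F\le2/K$. Lemmas \ref{hide} and \ref{separate} give
\begin{align*}
D^{(m)}(0,\bar\beta)=0,\qquad D(0,\bar\beta)\ge\frac\zeta{4\Delta}\Big(\kappa\bar\beta-\frac2{\sqrt K}\Big)\ge\frac{\zeta\kappa\bar\beta}{8\Delta}.
\end{align*}
Since $n$ can be arbitrarily large, this holds for infinitely many $N$ at every $m$. Thus (c) fails. $\blacksquare$

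\subsection{Proof of Theorem \ref{gap}}

Take $d=5$, $K=\lfloor(N/m_N)^{1/3}/300\rfloor$ and $n=\lfloor N/(K+3)\rfloor$. Use $n$ groups and $Kn$ followers, and leave the other players isolated. Both $K$ and $n$ tend to infinity. For large $N$ we have $n\ge N/(2K)$, so that $n_F\ge N/2$ and $m_N\le n/(3000K)^2$.

Let each follower independently draw five groups uniformly without replacement. A given set of $s\le m_N$ followers violates (\ref{expand}) only if at least $3s/2$ of its $5s$ draws hit a group that the set has already drawn. Given the earlier draws, each draw does so with probability at most $5s/n$. The probability that some set of $s$ followers violates (\ref{expand}) is therefore at most
\begin{align*}
\binom{Kn}{s}2^{5s}\Big(\frac{5s}n\Big)^{3s/2}\le\Big(1000K\sqrt{s/n}\Big)^s\le3^{-s}.
\end{align*}
These bounds add to at most $1/2$, so an $m_N$-expanding game exists. Lemma \ref{hide} gives (i).

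For (ii), Section \ref{examples} gives $\log M=O(\log N)$, so $r_N=O(\sqrt{\log N/N})$. If $\beta,\beta'\in C_0(y)$, then $D(\beta,\beta')\le r_N$ by Theorem \ref{main}(ii). Lemma \ref{separate} now yields
\begin{align*}
\kappa|\beta-\beta'|\le4r_N+\sqrt{2/K}=O\big((m_N/N)^{1/6}\big).\qquad\blacksquare
\end{align*}

\end{document}
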